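# The tempered spectrum of reductive $p$-adic groups: residues of intertwining operators as integrals of characters

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $G$ be a connected reductive group over a nonarchimedean local field $F$ of characteristic zero, and let $P=MN$ be a maximal parabolic subgroup. Let $\sigma$ be a discrete series representation of $M$ fixed by the nontrivial element of $N_G(M)/M$. The induced representation is irreducible exactly when the standard intertwining operator $A(s)$ has a pole at $s=0$, and the $R$-groups are built from these poles. This paper computes the residue from the twisted character of $\sigma$. There is no restriction on $G$, on $P$, on $\sigma$, or on the residual characteristic.

The idea of computing the residue along the orbits of $M$ in $N$ is due to Shahidi. He treated Siegel parabolic subgroups [Sh2] and abelian radicals [Sh3], and Varma [Va] studied further prehomogeneous cases. For supercuspidal representations of $GL_n\times SO_{2m+1}$, Goldberg and Shahidi [GS, Theorem 4.9] write the residue as a regular term plus singular terms, which they leave unevaluated. Spallone [Sp] recast such residues as weighted integrals, and Li [Li] related the elliptic term for even orthogonal groups to twisted endoscopy. Mitra and Spallone [MS] proved an integration formula for classical groups and stated an expected criterion for the pole. Beuzart-Plessis [BP] used the Siegel case to compute formal degrees. For quasi-split orthogonal and symplectic groups, reducibility can also be read from the parameters of [Ar]. The geometric formulas above all rely on an explicit description of the orbits. The argument given here needs none.

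The result is as follows. An element $x$ of a dense open subset $X$ of the opposite radical $\bar N$ has a Bruhat decomposition $x=n_1\mu(x)n_2$, with $\mu(x)$ in the nontrivial component of $N_G(M)$. Let $\Theta^0(\gamma)$ be the constant term of the local expansion of the twisted character at a semisimple element $\gamma$. At a regular element it is the value of the character. When the generic orbits of $M$ in $X$ are closed, we prove

$$\operatorname{Res}_{s=0}A(s)=\frac{1}{2\,d(\sigma)\log q}\ \lim_{k\to\infty}\int_{x\in M\backslash X,\ h(x)\le q^k}\Theta^0(\mu(x))\,d_{EP}x .$$

Here $d(\sigma)$ is the formal degree, $h$ is a height defined by the invariants of $M$, and $d_{EP}x$ weights each orbit by the Euler–Poincaré measure of its stabilizer. If the generic orbits are not closed, the formula still holds with a regularized orbital integral as integrand (Theorem 5.1). In neither case is there a singular term. The formula is a $p$-adic counterpart of the mean value criterion of Knapp and Stein [KS].

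Several of the tools are borrowed. Alternating sums over convex subsets of the building come from [ScS], [MeS] and [BKV]. Lemma 2.2 adapts the Hopf trace argument and Stallings' proof of Gottlieb's theorem. Motion in the building along Jacobson–Morozov cocharacters is used in the homogeneity theorems of Waldspurger and DeBacker (see [De]). We also use variants of Howe's nilpotence argument, of the microlocal Bertini–Sard theorem, and of Harish-Chandra's submersion principle.

Section 1 describes the kernel of $A(s)$. Section 2 defines a trace for such kernels. Section 3 evaluates it on the generic orbits, and Section 4 shows that the other orbits contribute nothing. The main theorem is in Section 5. Section 6 returns to the odd orthogonal groups.

## 1. Preliminaries

Fix a uniformizer $\varpi$, with $|\varpi|=q^{-1}$, and a nontrivial character $\psi$ of $F$. Groups are identified with their $F$-points, and boldface is used when the algebraic group is meant. Cocharacters are defined over $F$ unless otherwise stated. Let $\langle\ ,\ \rangle$ be a nondegenerate invariant symmetric form on $\mathfrak g$ extending the Killing form of $[\mathfrak g,\mathfrak g]$. Nilpotent elements of $\mathfrak m$ are understood to lie in $[\mathfrak m,\mathfrak m]$. We identify $\bar N$ with $\bar{\mathfrak n}$ when convenient.

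If $N_G(M)=M$, or if $N_G(M)$ does not fix $\sigma$, the induced representation is irreducible. So assume that $N_G(M)=M\sqcup\tilde M$, and that $(\sigma,V)$ extends to a unitary representation $\tilde\sigma$ of $N_G(M)$. Fix $w_0\in\tilde M$. Write $\delta_P=\nu^{2\kappa}$, where $\kappa>0$ and $\nu:M\to q^{\mathbb Z}$ is surjective. Put $I(s)=\operatorname{Ind}_P^G(\sigma\nu^s)$, and define $A(s):I(s)\to I(-s)$ by

$$A(s)f(g)=\tilde\sigma(w_0)\int_N f(w_0^{-1}ng)\,dn .$$

We use the following known facts.

**(F1)** ([Wa, IV–V], [Si1, Ch. 5], [Si2].) The integral converges for $\operatorname{Re}s>0$ and is rational in $q^{-s}$. Its poles on the imaginary axis are simple. A point $s_0$ of that axis is a pole if and only if $\sigma\nu^{s_0}\simeq\sigma\nu^{-s_0}$ and $I(s_0)$ is irreducible. For supercuspidal $\sigma$ there are no other poles. In particular $\operatorname{Res}_{s=0}A(s)$ is a scalar, which we denote by $\operatorname{res}(\tilde\sigma)$.

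**(F2)** ([Wa, II–III].) Let $S$ be a maximal split torus of $M$, and $P_0\supset S$ a minimal parabolic subgroup of $M$, with modulus $\delta_0$. Let $\Xi$ be Harish-Chandra's function for $M$ and a special maximal compact subgroup $K$. Put $\Xi(mw_0)=\Xi(m)$ and $\|\gamma\|=\|\operatorname{Ad}\gamma|_{\mathfrak m}\|$.

- We have $\int_K\Xi(mkm')dk=\Xi(m)\Xi(m')$ and $\Xi(\gamma m)\ll\Xi(\gamma)\|m\|^{O(1)}$. For dominant $a\in S$, $\Xi(a^{\pm1})=\delta_0(a)^{-1/2+o(1)}$.
- For some $\epsilon_0>0$, every coefficient of $\tilde\sigma$ is $O(\Xi(\gamma)\|\gamma\|^{-\epsilon_0})$.
- If $U$ is the radical of a proper parabolic subgroup of $M$, then $\int_U\Xi(u)\|u\|^{-\epsilon}du<\infty$ for all $\epsilon>0$, and $\int_U(\sigma(u)v,v)\,du=0$.

**(F3)** ([Cl].) The character of $\tilde\sigma$ on $\tilde M$ is a locally integrable function $\Theta$. For semisimple $\gamma\in\tilde M$ and small $Y\in\mathfrak m_\gamma$, one has $\Theta(\gamma\exp Y)=\sum_{\mathcal O}c_{\mathcal O}(\gamma)\hat\mu_{\mathcal O}(Y)$. The sum is over nilpotent orbits, $\hat\mu_{\{0\}}=1$, and $\hat\mu_{\mathcal O}(t^2Y)=|t|^{-\dim\mathcal O}\hat\mu_{\mathcal O}(Y)$. We put $\Theta^0(\gamma)=c_{\{0\}}(\gamma)$.

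Let $A_G$ and $A_M$ be the split centers. Put $M^1=\ker\nu$, $\Gamma=M^1/A_G$ and $\iota=[M:A_MM^1]$. Fix a Haar measure on $\Gamma$. Define $d(\sigma)$ using the measure $f\mapsto\iota^{-1}\sum_t\int_\Gamma f(gt)dg$ on $M/A_M$, where $t$ runs over representatives of $M/A_MM^1$. Let $E_0$ be an orthogonal projection of $V$ of rank one, and put $E=d(\sigma)\iota^{-1}\sum_t\sigma(t)E_0\sigma(t)^{-1}$. By Schur orthogonality,

$$\operatorname{tr}E=d(\sigma),\qquad\int_\Gamma\operatorname{tr}\big(T\sigma(g)E\sigma(g)^{-1}\big)dg=\operatorname{tr}T\quad(T\in V\otimes V^\vee),\tag{1.1}$$

and the integral converges absolutely.

Let $X=\bar N\cap N\tilde MN$, and write $x\in X$ as $n_1\mu(x)n_2$. The map $\mu:X\to\tilde M$ commutes with inversion and with conjugation by $M$. Put $|x|=\nu(\mu(x)w_0)^{-1}$. The set $X$ is the nonvanishing locus of the polynomial

$$p_0(x)=\det\big(\operatorname{pr}_{\mathfrak n}\operatorname{Ad}(w_0x)|_{\mathfrak n}\big),$$

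and $|p_0(x)|=|x|^{2\kappa}$. So $X^k=\{|x|=q^{-k}\}$ is open and closed in $\bar N$. We have $|x^{-1}|=|x|$ and $|gxg^{-1}|=\nu(g)^{-2}|x|$ for $g\in M$.

Normalize $dx$ so that $\int_{\bar N}\Psi(x)dx=\int_N\Psi(w_0^{-1}n)dn$ whenever $\Psi(pg)=\delta_P(p)\Psi(g)$. The measure $d^*x=|x|^{-\kappa}dx$ is $M$-invariant. For $\phi\in C_c^\infty(\bar N)$, set

$$B^k(\phi)=\int_{X^k}\phi(x)\,\tilde\sigma(\mu(x))\,d^*x .$$

**Lemma 1.1.** *Let $v\in V$. If $\phi(1)=0$, then $B^k(\phi)v\to0$ as $k\to\infty$. In general,*
$$\sum_{i=0}^{2\iota-1}B^{k+i}(\phi)v\longrightarrow 2\iota\log q\cdot\operatorname{res}(\tilde\sigma)\,\phi(1)v .$$
*Both sequences converge exponentially fast. They are eventually constant if $\sigma$ is supercuspidal.*

*Proof.* Let $f_s\in I(s)$ be supported in $P\bar N$, with $f_s(x)=\phi(x^{-1})v$. If $x=n_1mw_0^{-1}n_2$, then $w_0^{-1}n_2=m^{-1}n_1^{-1}x$, and hence $dn_2=\delta_P(m)dx$. After replacing $x$ by $x^{-1}$ we get
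$$A(s)f_s(1)=\sum_kq^{-ks}B^k(\phi)v .$$
All terms lie in a fixed finite dimensional space. By (F1) and Schur's lemma, the residue of $A(s)$ at an imaginary pole $s_0$ is induced by an isomorphism $\sigma\nu^{s_0}\to\sigma\nu^{-s_0}$. So if $\phi(1)=0$, the series has no pole in $\operatorname{Re}s\ge0$. This gives the first assertion.

Choose $a\in A_M$ with $\nu(a)=q^\iota$, and put $\phi^a(x)=\phi(axa^{-1})$. Then $B^{k+2\iota}(\phi)-B^k(\phi)=B^k(\phi^a-\phi)$. Hence $B^k(\phi)v$ converges exponentially along each class modulo $2\iota$. The residue of the series at $0$ is the sum of these limits divided by $2\iota\log q$. For supercuspidal $\sigma$ and $\phi(1)=0$, the series is a Laurent polynomial. ∎

**Lemma 1.2.** *Let $x\in\bar N$, and let $\mathfrak m_x$ be its centralizer in $\mathfrak m$.*

(a) *The map $Z\mapsto Y_Z(x)=\operatorname{pr}_{\mathfrak m}\operatorname{Ad}(x^{-1})Z$ sends $\mathfrak n$ onto $\mathfrak m_x^\perp\subset\mathfrak m$.*

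(b) *Suppose $nx=x'mn'$, with $n,n'\in N$, $x'\in\bar N$ and $m\in M$. Then $x'\in X$ if and only if $x\in X$, and in that case $\mu(x')=\mu(x)m^{-1}$.*

(c) *For $x\in X$, the image of $\mu^{-1}d\mu:T_xX\to\mathfrak m$ contains $\mathfrak m_x^\perp$.*

*Proof.* An element $\xi\in\mathfrak m$ is orthogonal to the image in (a) exactly when $\operatorname{Ad}(x)\xi\in\mathfrak p$. Since $\operatorname{Ad}(x)\xi\in\xi+\bar{\mathfrak n}$, this means $\xi\in\mathfrak m_x$. Part (b) follows from $x'=nxn'^{-1}m^{-1}$. Differentiating it in $n$ gives (c). ∎

The polynomial $p_0$ transforms under $\mathbf M$ by a character. Let $\mathbf M_1$ be its kernel. Choose nonconstant homogeneous generators $p_1,\dots,p_l$ of $F[\bar{\mathfrak n}]^{\mathbf M_1}$ such that $p_i$ transforms like $p_0^{j_i}$, with $j_i>0$. Let $\mathcal X=\operatorname{Spec}F[X]^{\mathbf M}$. Its coordinate ring is generated by the $p_i/p_0^{j_i}$. Define the *height* on $\mathcal X(F)$, and hence on $X$, by
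$$h=\max_i\big|p_i/p_0^{j_i}\big|^{1/(2\kappa j_i)} .$$
The function $h(x)|x|=\max_i|p_i(x)|^{1/(2\kappa j_i)}$ extends continuously to $\bar N$ and vanishes at $1$.

**Lemma 1.3.** *Some compact set meets every $\Gamma$-orbit in $\{x\in\bar N:h(x)|x|\le1\}$.*

*Proof.* Fix a norm on $\bar{\mathfrak n}$ with values in $q^{\mathbb Z}\cup\{0\}$. If the lemma fails, the set contains an unbounded sequence of vectors, each of least norm in its orbit. After rescaling, a subsequence converges to some $y\ne0$. This vector has least norm in its orbit, and all $p_i(y)$ vanish. By Kempf's rational form of the Hilbert–Mumford criterion [Ke], a cocharacter of $\mathbf M_1$ contracts $y$ to $0$. This is a contradiction. ∎

## 2. Euler–Poincaré functions and the trace of a kernel

Let $d$ be the dimension of the radical of $P_0$, and let $\pi$ be the representation of $M$ on $\Pi=\bigwedge^d\mathfrak m$. Let $M$ act on $W=\operatorname{End}\Pi$ by left multiplication. For dominant $a\in S$ we have $\|\pi(a)\|\asymp\delta_0(a)$. Thus $\pi:\Gamma\to W$ is proper.

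Let $\mathcal B$ be the reduced building of $M$, embedded $M^1$-equivariantly in that of $G$. The group $\Gamma$ acts on it properly and cocompactly. The Moy–Prasad filtrations [MP] give $\Gamma$-equivariant families of norms $\|\ \|_p$, $p\in\mathcal B$, on $\bar{\mathfrak n}$ and $\mathfrak m$. They induce such families on $\Pi$ and on $W=\Pi^{\dim\Pi}$. On the apartment of a maximal split torus, in terms of the weights $\chi$ of that torus,
$$\Big\|\sum_\chi y_\chi\Big\|_{p+\eta}=\max_\chi q^{-\langle\chi,\eta\rangle}\|y_\chi\|_p .$$
So $\log\|y\|_p$ is convex in $p$. Any point and any direction at infinity lie in a common apartment. This gives:

**(2.1)** *Let $\eta$ be a cocharacter of $M_{der}$. Along any ray in the direction $\eta$, the norm of a vector with $\eta$-weights $\ge0$ does not increase, and the norm of a vector with $\eta$-weights $>0$ tends to $0$.*

Write $\bar{\mathfrak n}_p,\mathfrak m_p,W_p$ for the unit balls. By Lemma 1.3, we may rescale the norms on $\bar{\mathfrak n}$ so that
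$$\{h(x)|x|\le1\}\subset\textstyle\bigcup_p\bar{\mathfrak n}_p .\tag{2.2}$$
Choose a locally finite $M$-invariant triangulation of $\mathcal B$ such that these lattices are constant on each open cell $c$. After barycentric subdivision, the stabilizer $\Gamma_c$ fixes $c$ pointwise.

Let $Z$ be a locally compact totally disconnected $\Gamma$-space. A function in $C_c^\infty(Z)$ is called *null* if it is a finite sum of functions $\varphi-g\varphi$, with $\varphi\in C_c^\infty(Z)$ and $g\in\Gamma$.

**Definition 2.1.** A *convex system* on $Z$ is a family of compact open sets $Z_c$ such that $gZ_c=Z_{gc}$ and every set $\mathcal B(z)=\bigcup_{c:\,z\in Z_c}c$ is closed and convex. Its Euler–Poincaré function is
$$\mathrm{EP}=\sum_{c\in\Gamma\backslash\mathcal B}(-1)^{\dim c}\operatorname{vol}(\Gamma_c)^{-1}1_{Z_c},$$
the sum being over fixed representatives.

The lattices above, their products, and their intersections with closed invariant subsets form convex systems.

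**Lemma 2.2.** (a) *If two convex systems have the same union $\bigcup_cZ_c$, their Euler–Poincaré functions differ by a null function.*

(b) *Let $u:Z\to\Gamma$ be continuous, with $u(gz)=gu(z)g^{-1}$ and $u(z)z=z$. If no $u(z)$ lies in a compact subgroup, then $\mathrm{EP}$ is null.*

*Proof.* Let $C_z$ and $C'_z$ be the complexes of finite complex-valued chains of $\mathcal B(z)$ and $\mathcal B'(z)$. By a *map* we mean an equivariant family of linear maps $T_z$ between such complexes, with $z\mapsto T_zc$ locally constant for each $c$. Its matrix entries $T(c',c)$ lie in $C_c^\infty(Z)$, and for fixed $c$ almost all of them vanish. For an endomorphism of degree zero, put
$$\operatorname{str}T=\sum_{c\in\Gamma\backslash\mathcal B}(-1)^{\dim c}\operatorname{vol}(\Gamma_c)^{-1}T(c,c),$$
taken modulo null functions. If $T$ and $T'$ have degrees $i$ and $-i$, then
$$\operatorname{str}(T'T)=\sum_{(c,c')\bmod\Gamma}\frac{(-1)^{\dim c}}{\operatorname{vol}(\Gamma_c\cap\Gamma_{c'})}\,T'(c,c')T(c',c)=(-1)^i\operatorname{str}(TT').$$
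In particular, homotopic chain maps have the same $\operatorname{str}$.

Each nonzero $C_z$ is a resolution of $\mathbb C$. Chain maps lifting the identity of $\mathbb C$, and homotopies between them, can therefore be built by induction on $\dim c$. At each step we must write a locally constant, $\Gamma_c$-equivariant family of cycles on $Z_c$ as a family of boundaries. A choice made at one point works in a neighborhood. We patch finitely many such choices, average over $\Gamma_c$, and transport by $\Gamma$.

In (a) this gives chain maps $T,T'$ with $T'T$ and $TT'$ homotopic to the identities. So the two identities have the same $\operatorname{str}$. In (b), the action of $u(z)$ on $C_z$ is homotopic to the identity. Its diagonal entries vanish, since $u(z)$ fixes no cell. ∎

For $\beta\in C_c^\infty(\mathfrak m)$, write $\beta(\xi)=\int\hat\beta(Y)\psi(\langle\xi,Y\rangle)dY$. For large $r$, define
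$$\operatorname{Op}_r(\beta)=\int_{\mathfrak m}\hat\beta(Y)\,\sigma(\exp\varpi^rY)\,dY\in V\otimes V^\vee .$$
This construction is $M$-equivariant. We have $\operatorname{Op}_{r+1}(\beta)=\operatorname{Op}_r(\beta(\varpi\,\cdot))$, and for fixed $v$ and large $r$, $\operatorname{Op}_r(\beta)v=\beta(0)v$. Put $\psi_Y=\psi(\langle\cdot,Y\rangle)$. For $Y$ in a given compact set and $r$ large, the Campbell–Hausdorff formula gives
$$\operatorname{Op}_r(\beta)\,\sigma(\exp\varpi^rY)=\sigma(\exp\varpi^rY)\operatorname{Op}_r(\beta)=\operatorname{Op}_r(\psi_Y\beta).\tag{2.3}$$

**Definition 2.3.** Let $\mathcal Y\subset\bar{\mathfrak n}$ be closed and $\Gamma$-stable. A *kernel* is a $\Gamma$-equivariant linear map $B:C_c^\infty(\mathcal Y)\to\operatorname{End}V$. It is *admissible* if every $(y,\xi)\in\mathcal Y\times\mathfrak m$, with $\xi$ nilpotent and $[\xi,y]\ne0$, has a neighborhood such that
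$$B(\phi)\operatorname{Op}_r(\beta)=0\quad\text{for all large }r$$
whenever $\phi\otimes\beta$ is supported in it. A family of kernels is *uniformly admissible* if the neighborhoods and the bounds on $r$ can be chosen in common.

Define $\mathcal K_r$ on $C_c^\infty(\mathcal Y\times\mathfrak m)$ by $\mathcal K_r(\phi\otimes\beta)=\operatorname{tr}(B(\phi)\operatorname{Op}_r(\beta))$. Let $\mathrm{EP}_1$ be the Euler–Poincaré function of the system $\bar{\mathfrak n}_c\times\mathfrak m_c$. Put
$$\mathcal Z_{\mathcal Y}=\{(y,\xi)\in\mathcal Y\times\mathfrak m:\ \xi\text{ nilpotent},\ [\xi,y]=0\}.$$
The sets $\Sigma_R=\{p:\varpi^R\,\mathrm{id}_\Pi\in W_p\}$ are finite convex subcomplexes exhausting $\mathcal B$. Put $\Omega_R=\bigcup_{p\in\Sigma_R}\bar{\mathfrak n}_p$. A nonempty finite convex complex has Euler characteristic one, so
$$1_{\Omega_R}=\sum_{c\subset\Sigma_R}(-1)^{\dim c}1_{\bar{\mathfrak n}_c}.\tag{2.4}$$

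**Proposition 2.4.** *Let $B$ be admissible.*

(a) *If the restriction of $\varphi$ to $\mathcal Z_{\mathcal Y}$ is null, then $\mathcal K_r(\varphi)=0$ for large $r$.*

(b) *There is an $r_0$ such that, for all $r\ge r_0$,*
$$\mathcal K_r(\mathrm{EP}_1)=\lim_{R\to\infty}\operatorname{tr}\big(B(1_{\Omega_R})E\big).$$
*One $r_0$ serves for all members of a uniformly admissible family.*

We denote the number in (b) by $\operatorname{Tr}_\Gamma B$.

*Proof.* On $C_c^\infty(\mathcal Y\times\mathfrak m\times W)$, define
$$\mathcal K_{r,R}(\phi\otimes\beta\otimes\omega)=\int_\Gamma\omega(\varpi^R\pi(g))\operatorname{tr}\big(B(\phi)\operatorname{Op}_r(\beta)\sigma(g)E\sigma(g)^{-1}\big)dg .$$
Let $\mathcal Z$ be the closed set of $(y,\xi,w)$ with $(y,\xi)\in\mathcal Z_{\mathcal Y}$ and $d\pi(\xi)w=0$.

*Claim. If $\varphi|_{\mathcal Z}$ is null, then $\mathcal K_{r,R}(\varphi)=0$ for all $R$ and all $r\ge r(\varphi)$.*

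The functional is $\Gamma$-invariant, and test functions extend from closed subsets. So we may assume $\varphi|_{\mathcal Z}=0$. By a partition of unity, we may assume that $\varphi=\phi\otimes\beta\otimes\omega$ is supported near a point $(y_0,\xi_0,w_1)\notin\mathcal Z$. If $\xi_0$ is nilpotent and $[\xi_0,y_0]\neq0$, admissibility applies. Otherwise, either $\xi_0$ is not nilpotent or $d\pi(\xi_0)w_1\ne0$.

Choose a lattice $\Lambda\subset\mathfrak m$ such that $\exp\Lambda$ fixes $EV$. Choose a lattice $\Lambda_1$ such that $\beta$ is invariant under translation by the dual lattice $\Lambda_1^\vee$. Average (2.3) over $Y\in\Lambda_1\cap\varpi^{-r}\operatorname{Ad}(g)\Lambda$. For $r$ large, independently of $g$, this shows that $\operatorname{Op}_r(\beta)\sigma(g)E=0$ unless the support of $\beta$ contains some $\xi=\operatorname{Ad}(g)\xi'$ with $\xi'\in\varpi^r\Lambda^\vee$.

For such a $\xi$, each invariant polynomial without constant term is $O(q^{-r})$. If also $w=\varpi^R\pi(g)$ lies in the support of $\omega$, then $d\pi(\xi)w=w\,d\pi(\xi')=O(q^{-r})$. For large $r$, one of these bounds fails throughout a neighborhood of $(\xi_0,w_1)$. This proves the claim, and $r(\varphi)$ is uniform in a uniformly admissible family.

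By (1.1) and dominated convergence, $\mathcal K_{r,R}(\varphi\otimes\omega)\to\omega(0)\mathcal K_r(\varphi)$ as $R\to\infty$. With the claim and the invariance of $\mathcal K_r$, this gives (a).

For (b), let $\mathrm{EP}_2$ and $\mathrm{EP}'_2$ belong to the systems $\bar{\mathfrak n}_c\times\mathfrak m_c\times W_c$ and $\bar{\mathfrak n}_c\times\varpi^{-1}\mathfrak m_c\times W_c$. Take $(y,\xi,w)\in\mathcal Z$, and let $\eta$ be a Jacobson–Morozov cocharacter of $\xi$. Then $\xi$ has weight $2$. The vectors $y$ and $w$ are killed by $\xi$, so they have weights $\ge0$. By (2.1), the two systems have the same union on $\mathcal Z$. Lemma 2.2(a) and the claim now give
$$\mathcal K_{r+1,R}(\mathrm{EP}_2)=\mathcal K_{r,R}(\mathrm{EP}_2')=\mathcal K_{r,R}(\mathrm{EP}_2)$$
for all $R$ and all $r\ge r_0$.

Fix $R$ and let $r\to\infty$. The operators $\operatorname{Op}_r$ drop out. Unfolding the integral over $\Gamma$ and using (2.4), we find
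$$\mathcal K_{r,R}(\mathrm{EP}_2)=\sum_{c\subset\Sigma_R}(-1)^{\dim c}\operatorname{tr}\big(B(1_{\bar{\mathfrak n}_c})E\big)=\operatorname{tr}\big(B(1_{\Omega_R})E\big)\qquad(r\geq r_0).$$
Now fix $r$ and let $R\to\infty$. ∎

The kernel $\phi\mapsto\phi(1)\,\mathrm{id}_V$ on $\bar N$ is admissible. For it, the proposition gives a version of the formal degree formula of [ScS]:
$$\sum_{c\in\Gamma\backslash\mathcal B}(-1)^{\dim c}\operatorname{vol}(\Gamma_c)^{-1}\operatorname{tr}\operatorname{Op}_r(1_{\mathfrak m_c})=d(\sigma)\qquad(r\gg0).\tag{2.5}$$

## 3. The generic orbits

**Lemma 3.1.** *The kernels $B^k$, $k\in\mathbb Z$, are uniformly admissible.*

*Proof.* Suppose $\xi_0\notin\mathfrak m_{x_0}$. By Lemma 1.2(a), there is a $Z\in\mathfrak n$ such that $\psi(\langle\xi,Y_Z(x)\rangle)$ equals a constant $\zeta\ne1$ near $(x_0,\xi_0)$. Let $\phi\otimes\beta$ be supported there.

For $x\in\operatorname{supp}\phi$ and large $r$, write $\exp(\varpi^rZ)x=x'mn'$ as in Lemma 1.2(b). As $r\to\infty$, the map $x\mapsto x'$ tends to the identity together with its derivative, and $\varpi^{-r}\log m\to Y_Z(x)$ uniformly. So for large $r$ the map preserves $\phi$, the measure $dx$, and every $X^k$. Changing variables and using (2.3), we get
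$$B^k(\phi)\operatorname{Op}_r(\beta)=\zeta^{-1}B^k(\phi)\operatorname{Op}_r(\beta).$$
None of the choices involved $k$. ∎

Let $X_b$ be the fiber of $X\to\mathcal X$ over $b$.

**Lemma 3.2.** *There is a smooth dense open $\mathcal X'\subset\mathcal X$, over which $X\to\mathcal X$ is smooth, with the following property. If $b\in\mathcal X'$, $x\in X_b$, and a nilpotent $\xi\in\mathfrak m$ is orthogonal to $\mu^{-1}d\mu(T_xX_b)$, then $\xi\in\mathfrak m_x$.*

*Proof.* We may work over $\bar F$. Consider the variety of pairs $(x,\xi)$ with $\xi$ nilpotent and $\operatorname{Ad}(\mu(x))\xi=\xi$. Cut it into finitely many smooth pieces, on each of which $\xi$ stays in one orbit. By generic smoothness, choose $\mathcal X'$ so that $X$ and all the pieces are smooth over it.

The form $\langle\xi,\mu^{-1}d\mu\rangle$ vanishes on each piece. Indeed, it vanishes along the $\mathbf M$-orbits. After subtracting a vector tangent to the orbit, we may assume that a given tangent vector has $\dot\xi=0$. Then $Y=\mu^{-1}\dot\mu$ commutes with $\xi$. By Jacobson–Morozov, $\xi\in[\mathfrak m,\xi]$, and hence $\langle\xi,Y\rangle=0$.

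Let $x$ and $\xi$ be as in the statement. The fiber $X_b$ contains the orbit of $x$, so $\mu(x)$ fixes $\xi$. Thus $(x,\xi)$ lies on one of the pieces, and the tangent space of that piece maps onto $T_b\mathcal X$. It follows that $\xi$ is orthogonal to all of $\mu^{-1}d\mu(T_xX)$. Now apply Lemma 1.2(c). ∎

Shrink $\mathcal X'$ so that it carries a nowhere vanishing volume form. Let $db$ be the associated measure, and let $d_bx=d^*x/db$ on $X_b$. For $b\in\mathcal X'(F)$, put $X_b^k=X_b\cap X^k$, which is closed in $\bar N$, and
$$B_b^k(\phi)=\int_{X_b^k}\phi(x)\,\tilde\sigma(\mu(x))\,d_bx .$$

**Lemma 3.3.** *The kernel $B_b^k$ is admissible. If $q^k\ge h(b)$, then $\operatorname{Tr}_\Gamma B_b^{k+2}=\operatorname{Tr}_\Gamma B_b^k$.*

*Proof.* Let $\xi_0\notin\mathfrak m_{x_0}$ be nilpotent. Lemma 3.2 provides $Z\in T_{x_0}X_b$ with $\psi(\langle\xi_0,\mu^{-1}d\mu(Z)\rangle)\ne1$. Repeat the proof of Lemma 3.1, taking for $x\mapsto x'$ translation by $\varpi^rZ$ in a chart of $X_b$.

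Let $q^k\ge h(b)$. By (2.2), and by (2.1) applied to Jacobson–Morozov cocharacters, the sets $\bar{\mathfrak n}_c\times\mathfrak m_c$ cover $\mathcal Z_{X_b^k}$ and $\mathcal Z_{X_b^{k+2}}$. Take $g\in M$ with $\nu(g)=q$. It carries $B_b^k$ to $B_b^{k+2}$. So $\operatorname{Tr}_\Gamma B_b^{k+2}$ is computed from $B_b^k$ and the convex system $g^{-1}(\bar{\mathfrak n}_{gc}\times\mathfrak m_{gc})$. This system also covers $\mathcal Z_{X_b^k}$. Lemma 2.2(a) and Proposition 2.4(a) give the equality. ∎

**Definition 3.4.** For $b\in\mathcal X'(F)$ and any $k$ with $q^k\ge h(b)$, put
$$\Phi(b)=\operatorname{Tr}_\Gamma B_b^k+\operatorname{Tr}_\Gamma B_b^{k+1}=\lim_{R\to\infty}\int_{(X_b^k\cup X_b^{k+1})\cap\Omega_R}\operatorname{tr}\big(\tilde\sigma(\mu(x))E\big)\,d_bx .$$

Thus $\Phi(b)$ is a regularized integral of a matrix coefficient over the orbits above $b$. By Proposition 2.4(b), it is also the value of $\Theta$ on an explicit test function.

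Suppose that $\mathbf X_b$ is a single $\mathbf M$-orbit, and let $x\in X_b$. The stabilizer $\mathbf M_x$ is reductive by Matsushima's criterion, and $\Gamma_x=M_x/A_G$. Let $dg_x$ be the Haar measure on $\Gamma_x$ for which $d_bx=dg/dg_x$.

Serre's Euler–Poincaré measure on $\Gamma_x$ [Se, §3] is
$$\sum_c(-1)^{\dim c}\operatorname{vol}(\Gamma_{x,c})^{-1}\,dg_x .$$
The sum is over the orbits of cells in any contractible locally finite complex on which $\Gamma_x$ acts properly and cocompactly, with stabilizers fixing their cells pointwise. Write this measure as $\operatorname{ep}(x)\,dg_x$. If $\Gamma_x$ is compact, then $\operatorname{ep}(x)=\operatorname{vol}(\Gamma_x)^{-1}$. If the center of $M_x^\circ/A_G$ is noncompact, then $\operatorname{ep}(x)=0$.

**Proposition 3.5.** *Let $b\in\mathcal X'(F)$, and suppose that $\mathbf X_b$ is a single $\mathbf M$-orbit. Then $\mu(x)$ is semisimple for $x\in X_b$, and*
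$$\Phi(b)=\sum_{x\in M\backslash X_b}\operatorname{ep}(x)\,\Theta^0(\mu(x)).$$

*Proof.* Let $\gamma=\mu(x)$, and let $\xi$ be the logarithm of its unipotent part. Then $\xi$ is orthogonal to $\mu^{-1}d\mu(T_xX_b)=(\operatorname{Ad}\gamma^{-1}-1)\mathfrak m$. So $\xi\in\mathfrak m_x$ by Lemma 3.2. It is nilpotent and is centralized by the reductive group $\mathbf M_x$. Hence $\xi=0$.

Small elements $Z\in\mathfrak m$ have analytic coordinates $(Y',Y)\in(\operatorname{Ad}\gamma-1)\mathfrak m\times\mathfrak m_\gamma$, defined by
$$\gamma\exp Z=\exp(Y')\,\gamma\exp(Y)\exp(-Y').$$
After rescaling by $\varpi^r$, this change of coordinates tends to its derivative. So for large $r$ it carries $\hat\beta(Z)dZ$ to a fixed locally constant, compactly supported density of total mass $\beta(0)$. By (F3), $\operatorname{tr}(\tilde\sigma(\gamma)\operatorname{Op}_r(\beta))$ is then a polynomial in $q^r$ for large even $r$. Its constant term is $\beta(0)\Theta^0(\gamma)$.

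The $\Gamma_c$-orbits in the compact set $X_b^k\cap\bar{\mathfrak n}_c$ are open, hence finite in number. So for the kernel $B_b^k$, the number $\mathcal K_r(\mathrm{EP}_1)$ is also a polynomial in $q^r$ for large even $r$. It does not depend on $r$, and therefore equals its constant term:
$$\operatorname{Tr}_\Gamma B_b^k=\sum_{c\in\Gamma\backslash\mathcal B}\frac{(-1)^{\dim c}}{\operatorname{vol}\Gamma_c}\int_{X_b^k\cap\bar{\mathfrak n}_c}\Theta^0(\mu(x))\,d_bx=\sum_{x\in\Gamma\backslash X_b^k}\Theta^0(\mu(x))\sum_{c\in\Gamma_x\backslash\mathcal B(x)}\frac{(-1)^{\dim c}}{\operatorname{vol}\Gamma_{x,c}} .$$
The same finiteness shows that $\Gamma_x$ acts cocompactly on the convex set $\mathcal B(x)$. This set is nonempty by (2.2). So the inner sum is $\operatorname{ep}(x)$. Finally, each $M$-orbit meets $X^k\cup X^{k+1}$ in exactly one $\Gamma$-orbit. ∎

## 4. The singular orbits

As $R\to\infty$, the truncated integrals of Definition 3.4 could concentrate near $\mathcal X\smallsetminus\mathcal X'$. This is the kind of contribution recorded by the singular terms of [GS]. We show that no such concentration occurs.

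Let $Q=LU$ be a proper parabolic subgroup of $M$, and let $\bar U$ be the opposite radical. Let $\tilde Q$ be the set of elements of $\tilde M$ normalizing $Q$. It is empty or a single coset of $Q$. Put
$$\Pi_Q=\textstyle\bigwedge^{\dim U}\mathfrak u\wedge\bigwedge^{d-\dim U}\mathfrak q,\qquad D(\gamma)=\det\big(\operatorname{pr}_{\bar{\mathfrak u}}(\operatorname{Ad}\gamma^{-1}-1)|_{\bar{\mathfrak u}}\big)\quad(\gamma\in\tilde M).$$
For $\gamma\in\tilde Q$, duality gives $D(\gamma)=\det(\operatorname{Ad}\gamma-1|_{\mathfrak u})$.

**Lemma 4.1.** *Let $\mathcal V\subset X$ be open. Suppose that no cocharacter of $M_{der}$ has weights $>0$ on $\Pi_Q$ and weights $\ge0$ on a point of $\mathcal V$. Then:*

(a) *the map $x\mapsto\mu(x)Q$ from $\mathcal V$ to $\tilde M/Q$ is a submersion;*

(b) *$D\circ\mu$ does not vanish identically on any nonempty open subset of $\mathcal V\cap\mu^{-1}(\tilde Q)$.*

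*Proof.* Let $\eta$ be a cocharacter of a maximal split torus $S'\subset Q$. Choose a minimal parabolic subgroup $P'$, with $S'\subset P'\subset Q$, such that $\eta$ is antidominant on the Levi factor of $Q$. Let $2\rho'$ be the sum of the roots in the radical of $P'$. Then
$$\text{the least weight of }\eta\text{ on }\Pi_Q\text{ is }\langle2\rho',\eta\rangle .\tag{4.1}$$

(a) By Lemma 1.2(c), it is enough to prove $\mathfrak m_x\cap\mathfrak u=0$. Suppose that $\xi\ne0$ lies in this intersection, and let $\eta$ be a Jacobson–Morozov cocharacter of $\xi$. Every vector killed by $\xi$, in any representation, has weights $\ge0$. This applies to $x$.

Conjugating $\eta$ within its own parabolic subgroup does not change its weight filtrations. So we may assume that $\eta$ lies in $Q$. For each maximal parabolic subgroup containing $P'$, with radical $U'$, the element $\xi$ kills the line $\bigwedge^{\dim U'}\mathfrak u'$. Hence every fundamental weight for $P'$ is $\ge0$ on $\eta$. They do not all vanish on $\eta$, so $\langle2\rho',\eta\rangle>0$. By (4.1), this contradicts the hypothesis.

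(b) By (a), $\mathcal V\cap\mu^{-1}(\tilde Q)$ is a manifold. Suppose that $D\circ\mu$ vanishes on an open part of it. Choose $x$ there at which the multiplicity of the eigenvalue $1$ of $\operatorname{Ad}\mu(x)|_{\mathfrak u}$ is least. This multiplicity is positive, and it is constant near $x$.

Write $\mu(x)=\ell u$, with $u\in U$ and $\ell$ normalizing $L$. The elements $\mu(x)$ and $\ell$ have the same eigenvalues on $\mathfrak u$. Let $\theta$ be conjugation by the semisimple part of $\ell$, and let $\operatorname{pr}$ be the $\theta$-equivariant projection of $\mathfrak u$ onto $\mathfrak u^\theta$. Define $H\in\mathfrak l$ by
$$\langle H,Y\rangle=\operatorname{tr}\big(\operatorname{pr}\circ\operatorname{ad}Y|_{\mathfrak u^\theta}\big)\qquad(Y\in\mathfrak l).$$
This linear form is the logarithmic derivative at $\ell$ of the product of the eigenvalues close to $1$. That product is constant along our manifold. By Lemma 1.2(c), $H$ is therefore orthogonal to $\mathfrak m_x^\perp\cap\mathfrak q$. That is, $H\in\mathfrak m_x+\mathfrak u$. Taking semisimple parts, we find that a $U$-conjugate of $H$ lies in $\mathfrak m_x$.

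Over $\bar F$, the automorphism $\theta$ preserves a Borel subgroup of $\mathbf L$ and a maximal torus $\mathbf T$ in it [St2, 7.5]. The element $H$ is fixed by $\theta$ and by $\mathbf T^\theta$. The latter group contains the image of a regular cocharacter of $\mathbf L$, so $H\in\mathfrak t^\theta$. On $\mathfrak t^\theta$, the form $\langle H,\cdot\rangle$ is a nonempty sum of restrictions of roots of $\mathfrak u$. Averaging these roots over their $\theta$-orbits shows that $H$ is a nonempty combination of coroots of $\mathfrak u$ with positive rational coefficients.

So a positive multiple of $H$ is the derivative of a cocharacter $\eta$ of $L\cap M_{der}$. It is defined over $F$ because $H$ is. The description by coroots holds for every maximal torus of $\mathbf L$ containing $\eta$, since these tori are conjugate under the centralizer of $\eta$. Hence $\langle2\rho',\eta\rangle>0$, and $\eta$ has weights $>0$ on $\Pi_Q$. The space $\Pi_Q$ is $U$-stable, and a $U$-conjugate of $\eta$ fixes $x$. This contradicts the hypothesis. ∎

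Let $\mathcal U\subset\bar{\mathfrak n}\times W$ be the set of pairs $(y,w)$ for which some cocharacter of $M_{der}$ has weights $\ge0$ on $y$ and weights $>0$ on $w$. It is the union of the $K$-translates of finitely many linear subspaces, so it is closed. It contains $\bar{\mathfrak n}\times\{0\}$. It is stable under $M$, and under right multiplication of $w$ by $\pi(M)$.

Let $S^+$ be the set of elements $\eta(\varpi^{-1})$, where $\eta$ is a dominant cocharacter of $S\cap M_{der}$.

**Lemma 4.2.** *Let $v\in V$, and let $\varphi\in C_c^\infty(X^k\times W)$ vanish on $\mathcal U$. There is an $\epsilon>0$ such that*
$$\int_{X^k}\chi(x)\,\varphi(x,\varpi^R\pi(a))\,\big(\tilde\sigma(a^{-1}\mu(x)a)v,v\big)\,d^*x\ll\delta_0(a)^{-1-\epsilon},$$
*uniformly in $a\in S^+$, in $R\in\mathbb Z$, and in measurable $\Gamma$-invariant functions $\chi$ with $|\chi|\le1$.*

*Proof.* Suppose not. Then there is a sequence of triples $(a,R,\chi)$ along which $t=\log_q\delta_0(a)\to\infty$ and the integral has absolute value at least $q^{-t-o(t)}$. Write $a=\eta(\varpi^{-1})$. After passing to a subsequence, $\eta/t\to\lambda\neq0$ and $\varpi^R\pi(a)\to w$. Then $\varphi(\cdot,\varpi^R\pi(a))$ is eventually the fixed function $\varphi(\cdot,w)$. Let $\mathcal V$ be its support, a compact open set.

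Let $Q=LU$ be the parabolic subgroup defined by $\lambda$. The image of $w$ lies in the highest $\lambda$-weight space of $\Pi$, which is $\Pi_Q$. Since $\varphi$ vanishes on $\mathcal U$, Lemma 4.1 applies to $\mathcal V$. There is a $c_1>0$ such that $|\alpha(a)|\ge q^{2c_1t}$ for the roots $\alpha$ of $\mathfrak u$. For the roots of $\mathfrak l$ we have $|\alpha(a)|=q^{o(t)}$.

For $u$ in a fixed compact subset of $Q$, we have $\|a^{-1}ua\|=q^{o(t)}$. So on compact subsets of $\tilde M$, the function $\Xi(a^{-1}\gamma a)$ depends only on $\gamma Q$, up to a factor $q^{o(t)}$. By (F2), $\int_K\Xi(a^{-1}kw_0a)dk=q^{-t+o(t)}$. Lemma 4.1(a) therefore gives
$$\int_{\mathcal V'}\Xi(a^{-1}\mu(x)a)\,d^*x\le\varrho\,q^{-t+o(t)}\tag{4.2}$$
whenever $\mathcal V'\subset\mathcal V$ meets each fiber of $\mathcal V\to\tilde M/Q$ in a set of measure at most $\varrho$.

Apply Lemma 4.1(b) and the Weierstrass preparation theorem in charts adapted to this submersion. We obtain a compact open neighborhood $\mathcal V_1\subset\mathcal V$ of $\mathcal V\cap\mu^{-1}(\tilde Q)$, and a constant $c_2>0$, such that $\{x\in\mathcal V_1:|D(\mu(x))|<q^{-j}\}$ has measure $O(q^{-c_2j})$ in every fiber. Take $j=\lfloor\epsilon_1t\rfloor$, with $\epsilon_1>0$ small, and divide $\mathcal V$ into three parts.

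*The complement of $\mathcal V_1$.* On this compact set, $\operatorname{Ad}\mu(x)$ does not preserve $\mathfrak q$. So it has a matrix entry from $\mathfrak q$ to $\bar{\mathfrak u}$ which is bounded below. Thus $\|a^{-1}\mu(x)a\|\gg q^{c_1t}$. By (F2) and (4.2), this part contributes at most $q^{-t-\epsilon_0c_1t+o(t)}$.

*The part of $\mathcal V_1$ where $|D\circ\mu|<q^{-j}$.* By (4.2), it contributes at most $q^{-t-c_2\epsilon_1t+o(t)}$.

*The part of $\mathcal V_1$ where $|D\circ\mu|\ge q^{-j}$.* Let $\Lambda\subset\mathfrak m$ be a lattice which is the sum of its intersections with the weight spaces of $S$. Put $K_i=\exp\varpi^i\Lambda$ and $\bar U_i=K_i\cap\bar U$. For large $t$, this part of $\mathcal V_1$ and the function $\chi\varphi(\cdot,w)$ are invariant under $\bar U_{2j}$. Also $v_a=\sigma(a)v$ is fixed by $K_{2j}\cap Q$. So, with $\gamma=\mu(x)$, we may replace the coefficient $(\tilde\sigma(\gamma)v_a,v_a)$ by the mean of
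$$\big(\tilde\sigma(\exp(Y_1)\,\gamma\exp(-Y_1)\exp(Y_2))\,v_a,\ v_a\big)$$
over $Y_1+Y_2\in\varpi^{2j}\Lambda$, with $Y_1\in\bar{\mathfrak u}$ and $Y_2\in\mathfrak q$.

Write this group element as $\gamma\exp\Psi(Y_1+Y_2)$. The derivative $\Psi'$ at $0$ is bounded and has determinant $D(\gamma)$. Hence $\Psi'^{-1}\Psi-\mathrm{id}$ has Lipschitz constant $O(q^{-j})$ on $\varpi^{2j}\Lambda$. So $\Psi$ carries the Haar probability measure of $\varpi^{2j}\Lambda$ to that of the lattice $\Psi'(\varpi^{2j}\Lambda)$, which contains $\varpi^{4j}\Lambda$. The resulting measure on $M$ is bi-invariant under $K_{4j}$.

Write $e_J$ for averaging over a compact group $J$. The mean is then bounded by
$$\|e_{K_{4j}}v_a\|\,\|e_{\gamma K_{4j}\gamma^{-1}}v_a\|\le\|e_{\bar U_{5j}}v_a\|^2=\frac1{\operatorname{vol}J}\int_{J}(\sigma(u)v,v)\,du,\qquad J=a^{-1}\bar U_{5j}a .$$
Here $\operatorname{vol}J=q^{t-5j\dim U+o(t)}$. If $5\epsilon_1<c_1$, then $\|u\|\gg q^{c_3t}$ on $\bar U\smallsetminus J$, with $c_3>0$ independent of $\epsilon_1$. By (F2), the integral over $J$ is minus the integral over $\bar U\smallsetminus J$, and so it is $O(q^{-\epsilon_0c_3t/2})$. Choose $\epsilon_1$ so that also $5\epsilon_1\dim U<\epsilon_0c_3/4$.

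All three parts are now $O(q^{-(1+\epsilon)t})$ for some $\epsilon>0$. This contradicts the choice of the sequence. ∎

**Proposition 4.3.** *For each $k$, the functions $\Phi_R(b)=\operatorname{tr}(B_b^k(1_{\Omega_R})E)$ converge in $L^1(\mathcal X'(F),db)$ to $\operatorname{Tr}_\Gamma B_b^k$.*

*Proof.* Each $\Phi_R$ is integrable, since $X^k\cap\Omega_R$ is compact. Pointwise convergence follows from Proposition 2.4. So it suffices to prove $\sum_R\|\Phi_{R+1}-\Phi_R\|_1<\infty$.

Let $\chi$ be measurable on $\mathcal X(F)$, with $|\chi|\le1$. For $\varphi\in C_c^\infty(\bar{\mathfrak n}\times W)$, put
$$\mathcal J_R(\varphi)=\int_\Gamma\int_{X^k}\chi(x)\,\varphi(x,\varpi^R\pi(g))\operatorname{tr}\big(\tilde\sigma(g^{-1}\mu(x)g)E\big)\,d^*x\,dg .$$
This functional vanishes on null functions. Let $\mathrm{EP}_3$ and $\mathrm{EP}'_3$ belong to the systems $\bar{\mathfrak n}_c\times W_c$ and $\bar{\mathfrak n}_c\times\varpi^{-1}W_c$. The part of $X$ not lying over $\mathcal X'$ has measure zero. So unfolding and (2.4) give
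$$\int\chi\,(\Phi_{R+1}-\Phi_R)\,db=\mathcal J_R(\mathrm{EP}_3'-\mathrm{EP}_3).$$
By (2.1), the two systems have the same union on $\mathcal U$. By Lemma 2.2(a), we may therefore replace $\mathrm{EP}_3'-\mathrm{EP}_3$ by a function $\varphi$ vanishing on $\mathcal U$. It does not depend on $R$ or $\chi$.

By the Cartan decomposition, $\Gamma$ is covered by the sets $\mathcal Ca\mathcal C$, $a\in S^+$, for a compact set $\mathcal C\subset M^1$. These sets have volume $O(\delta_0(a))$. For $g=k_1ak_2$, conjugate $x$ by $k_1$ and absorb $k_2$ in $\varphi$ and $E$. The inner integral becomes a sum of integrals as in Lemma 4.2, with $(\varphi,v)$ drawn from a fixed finite set.

On the support of $\varphi$, the norm of $w$ is bounded above and below. So each $a$ contributes for a bounded number of values of $R$. Taking the supremum over $\chi$ for each $R$, we get
$$\sum_R\|\Phi_{R+1}-\Phi_R\|_1\ll\sum_{a\in S^+}\delta_0(a)^{-\epsilon}<\infty .\qquad∎$$

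## 5. Poles of intertwining operators

Suppose that the generic $\mathbf M$-orbits in $\mathbf X$ are closed. By Popov's criterion [Po], this holds whenever the generic stabilizer is reductive. After shrinking $\mathcal X'$, each fiber over it is a single orbit. Summation over $M\backslash X_b$ against $\operatorname{ep}(x)\,db$ then defines a signed measure $d_{EP}x$ on the generic part of $M\backslash X$. It does not depend on the choice of $db$.

**Theorem 5.1.** *Let $G$ be any connected reductive group over $F$, and $P=MN$ a maximal parabolic subgroup with $N_G(M)\ne M$. Let $\sigma$ be a discrete series representation of $M$ with an extension $\tilde\sigma$ to $N_G(M)$.*

(a) *The function $\Phi$ is integrable on each set $\{h\le q^k\}$, and*
$$2\,d(\sigma)\log q\cdot\operatorname{Res}_{s=0}A(s)=\lim_{k\to\infty}\int_{b\in\mathcal X'(F),\ h(b)\le q^k}\Phi(b)\,db .$$
*The sequence converges exponentially fast. It is eventually constant if $\sigma$ is supercuspidal.*

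(b) *If the generic orbits are closed, the right side equals*
$$\lim_{k\to\infty}\int_{x\in M\backslash X,\ h(x)\le q^k}\Theta^0(\mu(x))\,d_{EP}x .$$

*Proof.* For $0\le i<2\iota$, let $\chi_i$ be the characteristic function of $\{h(x)|x|\le q^{-i}\}$ in $\bar N$. It is locally constant and $\Gamma$-invariant, and $\chi_i(1)=1$. On $X^{k+i}$ it is the characteristic function of $\{h\le q^k\}$. Put
$$B_k(\phi)=\sum_{i=0}^{2\iota-1}B^{k+i}(\chi_i\phi).$$
By Lemma 3.1, these kernels are uniformly admissible. We compute $\operatorname{Tr}_\Gamma B_k$ in the two ways given by Proposition 2.4(b).

First, for one large $r$ and all $k$,
$$\operatorname{Tr}_\Gamma B_k=\sum_{c\in\Gamma\backslash\mathcal B}\frac{(-1)^{\dim c}}{\operatorname{vol}\Gamma_c}\operatorname{tr}\big(B_k(1_{\bar{\mathfrak n}_c})\operatorname{Op}_r(1_{\mathfrak m_c})\big).$$
The sum is finite, and the $\operatorname{Op}_r(1_{\mathfrak m_c})$ are fixed operators of finite rank. So Lemma 1.1 and (2.5) give
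$$\operatorname{Tr}_\Gamma B_k\longrightarrow2\iota\log q\cdot\operatorname{res}(\tilde\sigma)\,d(\sigma),$$
at the stated rate.

Second, by Proposition 4.3 and Lemma 3.3,
$$\operatorname{Tr}_\Gamma B_k=\lim_{R\to\infty}\operatorname{tr}\big(B_k(1_{\Omega_R})E\big)=\int_{h\le q^k}\sum_{i=0}^{2\iota-1}\operatorname{Tr}_\Gamma B_b^{k+i}\,db=\iota\int_{h\le q^k}\Phi(b)\,db .$$
These integrals converge absolutely. This proves (a), and (b) follows from Proposition 3.5. ∎

**Corollary 5.2.** *The representation $\operatorname{Ind}_P^G\sigma$ is reducible if and only if the limit in Theorem 5.1 is zero.*

*Proof.* Combine the theorem with (F1). ∎

**Remark 5.3.** For general $G$, we do not claim that $\Phi$ is integrable over all of $\mathcal X'(F)$. When the generic orbits are not closed, $\Phi$ is given by Definition 3.4, and we have not expressed it through the coefficients $c_{\mathcal O}$.

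## 6. The odd orthogonal groups, and the connection with twisted endoscopy

We now specialize to the setting of [GS]. Let $G=SO(V_1\oplus V_0\oplus V_1^*)$, where $V_1$ is isotropic of dimension $n$ and $\dim V_0=2m+1$. Let $P$ be the stabilizer of $V_1$. Then $M=GL(V_1)\times SO(V_0)$, $\nu=|\det|$, and $2\kappa=2m+n$. Take $\sigma=\tau'\otimes\tau$, with both factors in the discrete series and $\tau'$ self-dual. Let $\tilde\tau'$ be an extension of $\tau'$ to the twisted space of nondegenerate bilinear forms on $V_1$.

An element of $\bar N$ has the form
$$x=\begin{pmatrix}1&0&0\\ C&1&0\\ -Y&-C^*&1\end{pmatrix},\qquad C:V_1\to V_0,\quad Y:V_1\to V_1^*,\quad Y+Y^*=C^*C .$$
It lies in $X$ exactly when $Y$ is invertible. Then $\mu(x)$ acts on $V_1$ by $-Y$, and on $V_0$ by $z=1-CY^{-1}C^*$. Up to conventions, the relation between $Y$ and $(-1)^nz$ is the norm correspondence of [GS].

The operator $\vartheta=-Y^{-1}Y^*$ preserves the form $Y$. We have $zC=C\vartheta$ and $1-\vartheta=Y^{-1}C^*C$. Let $V_1'\subset V_1$ and $V_0'\subset V_0$ be the sums of the generalized eigenspaces of $\vartheta$ and $z$ for the eigenvalues other than $\pm1$. Then $C$ maps $V_1'$ isomorphically onto $V_0'$.

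The element $(-1,-1)\in GL(V_1)\times O(V_0)$ acts trivially on $X$, so $M$ and this larger group have the same orbits. By the first fundamental theorems for $O(V_0)$ and $GL(V_1)$, the ring $F[\mathcal X]$ is generated by the coefficients of the characteristic polynomial of $\vartheta$.

Put $\ell=\min(m,\lfloor n/2\rfloor)$. There are at most $2\ell$ eigenvalues other than $\pm1$. The bound is attained, with distinct eigenvalues, by taking $C=1$ and $Y=(1-z)^{-1}$ on a summand of dimension $2\ell$. So we may shrink $\mathcal X'$ until these eigenvalues are the roots of a separable polynomial $f_b$ of degree $2\ell$. Let $T_b$ be the norm one torus of $F[t]/(f_b)$ for the involution $t\mapsto t^{-1}$. Call $b$ *elliptic* if $T_b$ is compact.

**Corollary 6.1.** *Let $n$ and $m$ be arbitrary.*

(a) *We have*
$$2\,d(\sigma)\log q\cdot\operatorname{Res}_{s=0}A(s)=\int_{b\ \mathrm{elliptic}}\Phi(b)\,db ,$$
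*and the integral converges absolutely.*

(b) *If $n\le2m+1$, or if $n$ is odd, then*
$$\Phi(b)=\sum_{x\in M\backslash X_b}\operatorname{ep}(x)\,\Theta^0_{\tilde\tau'}(-Y)\,\Theta^0_\tau((-1)^nz).$$

(c) *Let $n=2m$. For regular $z\in SO(V_0)$, let $Y_z$ be the form $((1-z)^{-1}u,u')$ on $(1-z)V_0\simeq V_1$. Let $D_{SO}$ be the Weyl discriminant. Up to a positive constant depending only on the measures, $d(\sigma)\operatorname{Res}_{s=0}A(s)$ equals*
$$\sum_T|W(T)|^{-1}\int_T|D_{SO}(z)|\,\Theta_{\tilde\tau'}(-Y_z)\,\Theta_\tau(z)\,dz .\tag{6.1}$$
*Here $T$ runs over the classes of elliptic maximal tori of $SO(V_0)$, each with volume one.*

*Proof.* (a) Suppose that $b$ is not elliptic, and choose $u\in T_b$ outside the maximal compact subgroup. For $x\in X_b$, let $u(x)\in M$ act by $u(\vartheta)$ on $V_1'$, by $u(z)$ on $V_0'$, and trivially on the remaining generalized eigenspaces. It fixes $x$, and it depends continuously and equivariantly on $x$. So it centralizes $M_x$, and fixes every $(x,\xi)\in\mathcal Z_{X_b^k}$. Lemma 2.2(b) and Proposition 2.4(a) give $\Phi(b)=0$.

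If $b$ is elliptic, the eigenvalues of $\vartheta$ are units. So $h$ is bounded on the elliptic set, and Theorem 5.1(a) applies.

(b) Work over $\bar F$. The pair $(C,Y)$ is the direct sum of its part on $V_1'\to V_0'$ and a remainder $V_1''\to V_0''$. The first part is determined up to isomorphism by $f_b$. If $n\le2m+1$, then $V_1''$ is zero or a line with anisotropic image. If $n>2m+1$ is odd, then $V_0''$ is a line. In that case the alternating part of $Y$ on $V_1''$ has a one dimensional radical, on which $C\ne0$. In both cases the remainder is unique up to isomorphism. So $\mathbf X_b$ is one orbit, and Proposition 3.5 applies.

(c) Suppose that $1-z$ has rank $2m$. For each isomorphism $C:V_1\to(1-z)V_0$, there is a unique $Y$ with $1-z=CY^{-1}C^*$. The relation $z^*z=1$ gives $Y+Y^*=C^*C$. So the open set of $\mathbf X$ where $C$ is injective is a principal $GL(V_1)$-bundle over $\{z:\operatorname{rank}(1-z)=2m\}$.

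This base contains all regular elements, so its complement in $SO(V_0)$ has codimension at least three [St1]. The quotient of the invariant form $\det(Y)^{-2m}dx$ by a Haar form on $GL(V_1)$ vanishes nowhere on the base. It is therefore a Haar form times a unit of $F[SO(V_0)]$, and such a unit is constant.

For generic $z$, the element $\mu(x)$ is regular and $M_x$ is isomorphic to the maximal torus centralizing $z$. Now (6.1) follows from (a), (b) and the Weyl integration formula. ∎

**Remark 6.2.** The sum (6.1) is the pairing of characters that underlies the regular term in [GS, §5]. By (c), this pairing alone accounts for the residue, as anticipated in [GS, Remark 5.5].

Suppose that $G$ is split, that $\tau$ and $\tau'$ are supercuspidal, and that $\tau$ is generic. Then $A(s)$ has a pole at $0$ exactly when $L(s,\tau'\times\tau)L(2s,\tau',\mathrm{sym}^2)$ does [Sh1]. By [GS, Proposition 5.3], the sum (6.1) is therefore nonzero exactly when $\tau'$ is the local transfer of $\tau$, or $L(s,\tau',\mathrm{sym}^2)$ has a pole at $0$. So the pairing characterizes the transfer among the $\tau'$ of symplectic type. For $\tau'$ of orthogonal type, it is nonzero for every such $\tau$.

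## References

[Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61, 2013.

[BKV] R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky, *On the depth r Bernstein projector*, arXiv:1504.01353.

[BP] R. Beuzart-Plessis, *The Hiraga–Ichino–Ikeda conjecture on formal degrees for classical groups*, arXiv:2508.08470.

[Cl] L. Clozel, *Characters of non-connected, reductive p-adic groups*, Canad. J. Math. 39 (1987).

[De] S. DeBacker, *Homogeneity results for invariant distributions of a reductive p-adic group*, Ann. Sci. ENS 35 (2002).

[GS] D. Goldberg, F. Shahidi, *The tempered spectrum of quasi-split classical groups III: The odd orthogonal groups*, arXiv:0906.2643.

[Ke] G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).

[KS] A. Knapp, E. Stein, *Intertwining operators for semisimple groups*, Ann. of Math. 93 (1971).

[Li] W.-W. Li, *On a pairing of Goldberg–Shahidi for even orthogonal groups*, arXiv:1203.4714.

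[MeS] R. Meyer, M. Solleveld, *Resolutions for representations of reductive p-adic groups via their buildings*, arXiv:0902.4856.

[MP] A. Moy, G. Prasad, *Unrefined minimal K-types for p-adic groups*, Invent. Math. 116 (1994).

[MS] A. Mitra, S. Spallone, *Towards a Goldberg–Shahidi pairing for classical groups*, arXiv:1601.03581.

[Po] V. L. Popov, *Stability criteria for the action of a semisimple group on a factorial manifold*, Math. USSR Izv. 4 (1970).

[ScS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).

[Se] J.-P. Serre, *Cohomologie des groupes discrets*, Ann. of Math. Studies 70, 1971.

[Sh1] F. Shahidi, *A proof of Langlands' conjecture on Plancherel measures; complementary series for p-adic groups*, Ann. of Math. 132 (1990).

[Sh2] F. Shahidi, *Twisted endoscopy and reducibility of induced representations for p-adic groups*, Duke Math. J. 66 (1992).

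[Sh3] F. Shahidi, *Poles of intertwining operators via endoscopy; the connection with prehomogeneous vector spaces*, Compositio Math. 120 (2000).

[Si1] A. Silberger, *Introduction to harmonic analysis on reductive p-adic groups*, Math. Notes 23, Princeton, 1979.

[Si2] A. Silberger, *The Knapp–Stein dimension theorem for p-adic groups*, Proc. AMS 68 (1978); correction, 76 (1979).

[Sp] S. Spallone, *Residues of intertwining operators for classical groups*, with an appendix by F. Shahidi, arXiv:0712.1511.

[St1] R. Steinberg, *Regular elements of semisimple algebraic groups*, Publ. Math. IHÉS 25 (1965).

[St2] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. AMS 80, 1968.

[Va] S. Varma, *On residues of intertwining operators in cases with prehomogeneous nilradical*, Canad. J. Math. 69 (2017).

[Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques, d'après Harish-Chandra*, J. Inst. Math. Jussieu 2 (2003).

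AMS Subject classification: 22E50, 22E35.
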